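\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry}
\usepackage[title]{appendix}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{punctthm}{Theorem \ref{thm:punctures}}
\newtheorem*{perthm}{Theorem \ref{thm:periodic}}
\newtheorem*{limcor}{Corollary \ref{cor:limit}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{observation}[equation]{Observation}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Punctures and minimal dilatations in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

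\begin{abstract}
We show that the leading term of the least pseudo-Anosov entropy on a surface of large genus depends on the number of punctures, even when that number stays fixed as the genus grows. We also show that near its lower limit the normalized least entropy is asymptotically periodic in the genus. This reduces McMullen's question on the existence of a limit to a congruence condition, but does not decide it.
\end{abstract}

\section{Introduction}

In this paper we use Dehn fillings of fibered 3-manifolds to study the least dilatation of a pseudo-Anosov map on a surface of large genus.

Let $S_{g,n}$ be the closed orientable surface of genus $g\ge2$ with $n$ marked points, or \textbf{punctures}. Let $\delta_{g,n}$ be the least dilatation of a pseudo-Anosov map of $S_{g,n}$, where punctures may be permuted, and write $\delta_g=\delta_{g,0}$. For fixed $n$, the \textbf{normalized least entropy}
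\[
E(g,n)=(2g-2)\log\delta_{g,n}
\]
is bounded above and away from zero. This is due to Penner when $n=0$ \cite{Pen91} and to Yazdi in general \cite{Yaz20}. Put
\[
L_n=\liminf_{g\to\infty}E(g,n),\qquad L_\infty=\liminf_{n\to\infty}L_n .
\]
Yazdi's bounds are uniform in $n$ once $g$ is large, so $L_\infty$ is finite.

A fixed number of punctures contributes a vanishing fraction of the Euler characteristic as $g\to\infty$. One may therefore ask whether it affects the leading term of $\log\delta_{g,n}$ at all. The known bounds leave this open, and none of the numbers $L_n$ is known. Our main result says that it does.

\begin{punctthm}[Punctures]
We have $L_\infty>L_0$. Moreover, for every $K<L_\infty$ there are $n_0$ and $\eta>0$ such that $E(g,n)>K$ whenever $n_0\le n\le\eta g$.
\end{punctthm}

Thus $\liminf_g(\delta_{g,n})^g>\liminf_g(\delta_g)^g$ for all but finitely many $n$, and $E(g,n)$ has no limit as $g\to\infty$ and $n/g\to0$. For closed surfaces, the existence of a limit is a well-known problem \cite[\S10]{McM00}.

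\begin{question*}[McMullen]
Does $g\log\delta_g$ converge as $g\to\infty$?
\end{question*}

Hironaka \cite{Hir10}, Aaber--Dunfield \cite{AD10} and Kin--Takasawa \cite{KT13} proved that $\limsup(\delta_g)^g\le(3+\sqrt5)/2$. The \textbf{golden ratio conjecture} \cite{Hir10} predicts that $(\delta_g)^g$ converges to this number. Theorem \ref{thm:punctures} shows that if the conjecture holds, then its analogue with $n$ punctures fails for every large $n$.

We do not answer McMullen's question. What we can prove is that below the threshold $L_\infty$, the only obstruction to convergence is a congruence condition on the genus.

\begin{perthm}[Periodicity]
Let $n\ge0$ and $K<L_\infty$. There is an integer $N\ge1$ such that each residue class $\rho$ modulo $N$ satisfies one of the following.
\begin{enumerate}[label=(\alph*)]
\item $E(g,n)>K$ for all large $g\in\rho$.
\item There are a real number $0<v_\rho\le K$ and an integer $\nu_\rho\ge n$ such that, for $g\in\rho$,
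\[
\frac1{\log\delta_{g,n}}=\frac{2g-2+\nu_\rho}{v_\rho}+O(g^{-1/2}).
\]
\end{enumerate}
\end{perthm}

Since $L_0<L_\infty$, this has content for closed surfaces. In particular it links McMullen's question to Farb's question of whether $\delta_g$ decreases with $g$ \cite[\S7]{Far06}.

\begin{limcor}
The sequence $E(g,0)$ converges to $L_0$ along an arithmetic progression. The following are equivalent:
\begin{enumerate}
\item $g\log\delta_g$ converges;
\item $g\log\delta_g$ converges along a set of density one;
\item $\limsup_g\,(\log\delta_{g+1})/(\log\delta_g)\le1$.
\end{enumerate}
In particular, if $\delta_g$ is eventually nonincreasing then McMullen's limit exists.
\end{limcor}

Here is the idea of the proofs. A sequence of maps with bounded normalized entropy has a subsequence lying in one \textbf{family}: a fibered cone in which the boundary slopes on some cusps have been prescribed. To carry more and more punctures, while these remain few compared with the genus, a family must have dimension at least three and a cusp whose slope can still vary. We show that such a family is never optimal for closed surfaces. Prescribing a well-chosen slope of height $q$ on that cusp lowers the genus by a fraction comparable to $1/q$. It also moves us a distance $O(1/q)$ from the best class in the family, but that class is a critical point, so the loss is only $O(1/q^2)$.

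The use of fibered cones to produce small dilatations goes back to McMullen \cite{McM00}. Farb, Leininger and Margalit \cite{FLM11} proved that all small dilatation maps come from finitely many manifolds, and Agol \cite{Ago11} reproved this with veering triangulations. The closest earlier work to ours is that of Kin, Kojima and Takasawa \cite{KKT13}. They compare the least normalized entropies of the Dehn fillings of the magic manifold by explicit computation, and they determine the asymptotics of the least dilatation among maps arising from that one manifold. Our families are modeled on their fillings. Our results concern the true minima, and the proofs do not require knowing which manifolds realize them. The price is that $n_0$, $\eta$ and $N$ come from compactness arguments and are not explicit.

Sharp results are known in other regimes: for fully punctured maps by Hironaka and Tsang \cite{HT22}, and for braids by Tsang and Zeng \cite{TZ24}, where the answer depends on the number of strands modulo $8$. See \cite{DLLP26} for a recent account. In Appendix \ref{app} we prove an elementary lemma on primitive lattice points which is needed for Theorem \ref{thm:periodic}.

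\section{Preliminaries}

All manifolds are orientable and all homeomorphisms of surfaces preserve orientation. Cohomology has real coefficients unless we say otherwise.

\subsection{Fibered cones and prongs}

A pseudo-Anosov map of a compact surface with nonempty boundary is \textbf{fully punctured} if its foliations have no interior singularities. Let $X$ be the mapping torus of such a map. The interior of $X$ is hyperbolic. We call the boundary tori $T_j$ of $X$ its \textbf{cusps}, and write $r_j\colon H^1(X)\to H^1(T_j)$ for the restriction maps.

The unit ball of the Thurston norm on $H^1(X)$ is a compact finite-sided polyhedron, and the class of the fiber lies in the open cone $C$ over one of its top-dimensional faces \cite{Thu86}. We call $(X,C)$ a \textbf{fully punctured cone}.

\begin{theorem}[Thurston, Fried]\label{thm:fried}
Every primitive integral class $\alpha\in C$ is dual to a connected cross section $S_\alpha$ of the suspension flow, and its Thurston norm is $-\chi(S_\alpha)$. The first return map $f_\alpha$ is pseudo-Anosov, and its foliations are the intersections of $S_\alpha$ with those of the flow.
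\end{theorem}

This is in \cite{Thu86,Fri79}; for manifolds with boundary see Landry \cite[\S2.2 and Appendix A]{Lan19}. In particular every $f_\alpha$ is fully punctured.

The stable prongs of the flow end on finitely many closed orbits in $\partial X$. Let $d_j\in H_1(T_j;\Z)$ be the sum of the classes of those lying in $T_j$. The nonzero linear function $\alpha\mapsto\alpha(d_j)$ is positive on the rational points of the open cone $C$, hence on all of $C$. In particular $r_j(\alpha)\ne0$ for $\alpha\in C$.

For a primitive integral class $\alpha\in C$, write
\[
r_j(\alpha)=c_j(\alpha)\,w_j(\alpha),
\]
where $c_j(\alpha)$ is a positive integer and $w_j(\alpha)\in H^1(T_j;\Z)$ is primitive. Then $S_\alpha$ has $c_j(\alpha)$ boundary circles on $T_j$. They are permuted transitively by $f_\alpha$, so each has
\[
p_j(\alpha)=\frac{\alpha(d_j)}{c_j(\alpha)}=w_j(\alpha)(d_j)
\]
prongs. Define the linear function $x(\alpha)=\frac12\sum_j\alpha(d_j)$. By the Euler--Poincar\'e formula $x(\alpha)=-\chi(S_\alpha)$, so $x$ agrees with the Thurston norm on $C$. The genus $g(\alpha)$ of $S_\alpha$ satisfies
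\begin{equation}\label{eq:genus}
2g(\alpha)-2=x(\alpha)-\sum_jc_j(\alpha).
\end{equation}

\subsection{Entropy and finiteness}

For primitive integral $\alpha\in C$, let $h(\alpha)$ be the logarithm of the dilatation of $f_\alpha$.

\begin{theorem}[Fried \cite{Fri82}, McMullen {\cite[\S5]{McM00}}]\label{thm:entropy}
The function $h$ extends to a positive real-analytic function on $C$ with $h(t\alpha)=h(\alpha)/t$ for $t>0$. On the open face $C\cap\{x=1\}$ it tends to infinity at the boundary.
\end{theorem}

\begin{theorem}[Farb--Leininger--Margalit \cite{FLM11}]\label{thm:flm}
For each $P>1$, the fully punctured pseudo-Anosov maps $f\colon S\to S$ with dilatation at most $P^{1/|\chi(S)|}$ have only finitely many mapping tori, up to homeomorphism.
\end{theorem}

The product $xh$ is constant on rays, and rational rays are dense in $C$. Also, each $X$ has finitely many fibered faces. So these two theorems give the following.

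\begin{observation}\label{obs:finite}
Fix $K$. Up to homeomorphism, only finitely many fully punctured cones contain a class with $xh\le K$. In each cone the set $\{\alpha\in C\mid x(\alpha)=1,\ h(\alpha)\le K\}$ is compact.
\end{observation}

\subsection{Marking cusps}

Let $\alpha\in C$ be primitive and integral. Let $I$ be a set of cusps, called the \textbf{marked} cusps, such that $p_j(\alpha)\ge3$ for all $j\notin I$. Collapse each boundary circle of $S_\alpha$ to a point, and mark the points coming from $I$.

\begin{observation}\label{obs:mark}
When $g(\alpha)\ge2$, the result is a pseudo-Anosov map of $S_{g,n}$ with entropy $h(\alpha)$, where $g=g(\alpha)$ and $n=\sum_{j\in I}c_j(\alpha)$. Every pseudo-Anosov map of $S_{g,n}$ arises in this way from a class with
\[
2g-2\le x(\alpha)\le 6g-6+2n.
\]
\end{observation}

For the second statement, blow up the marked points and the unmarked singularities. There are at most $4g-4+n$ of the latter, by the Euler--Poincar\'e formula.

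\subsection{Some notation}

We identify a cusp with its index. We fix Euclidean norms $|\cdot|$ on all the cohomology groups of each $X$ and its cusps. For a rational subspace $W\subset H^1(X)$ we put $\Lambda_W=W\cap H^1(X;\Z)$. An element of $\Lambda_W$ is primitive in $\Lambda_W$ if and only if it is primitive in $H^1(X;\Z)$.

\section{Families of fibers}

\subsection{Families and their values}

Let $(X,C)$ be a fully punctured cone and let $W\subset H^1(X)$ be a rational subspace meeting $C$. A cusp $j$ is \textbf{free} for $W$ if $r_j(W)=H^1(T_j)$. Otherwise $r_j(W)$ is a line, and we say $j$ is \textbf{pinned}. In that case let $w_j$ be the primitive integral vector spanning this line with $w_j(d_j)>0$, and define a linear function $\ell_j$ on $W$ by $r_j(\alpha)=\ell_j(\alpha)w_j$. It is positive on $W\cap C$, and equals $c_j$ on primitive integral classes there.

\begin{definition}
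We call $W$ a \textbf{family} if
\begin{enumerate}
\item $\dim W\ge2$,
\item $W=\{\alpha\in H^1(X)\mid r_j(\alpha)\in\R w_j\text{ for every pinned }j\}$, and
\item $w_j(d_j)\ge3$ for every pinned $j$.
\end{enumerate}
The cone $(X,C)$ is part of the data of the family. A family is \textbf{flexible} if it has a free cusp and $\dim W\ge3$. Otherwise it is \textbf{rigid}.
\end{definition}

Define a linear function on a family $W$ by
\[
y=y_W=x-\sum_{j\text{ pinned}}\ell_j .
\]
It takes integer values on the primitive integral classes in $W\cap C$. These generate $\Lambda_W$, so $y$ is integral on $\Lambda_W$. On $W\cap C$ we have $\ell_j(\alpha)\le\alpha(d_j)/3$, and hence
\begin{equation}\label{eq:compare}
x/3\le y\le x .
\end{equation}
For primitive integral $\alpha\in W\cap C$, equation \eqref{eq:genus} becomes
\begin{equation}\label{eq:genusW}
2g(\alpha)-2=y(\alpha)-\sum_{j\text{ free}}c_j(\alpha).
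\end{equation}
The \textbf{value} of $W$ is
\[
v(W)=\min_{\alpha\in W\cap C}y(\alpha)h(\alpha).
\]
The minimum is attained, by \eqref{eq:compare} and Observation \ref{obs:finite}. We call a class attaining it \textbf{optimal}.

The next two lemmas explain the distinction between rigid and flexible families.

\begin{lemma}\label{lem:rigid}
If $W$ is rigid, there is an integer $D\ge1$ with the following property. For every free cusp $j$ and every primitive integral $\alpha\in W\cap C$, the number $c_j(\alpha)$ divides $D$ and depends only on $\alpha$ modulo $D\Lambda_W$.
\end{lemma}

\begin{proof}
If there is a free cusp then $\dim W=2$. For each free $j$, the map $r_j\colon\Lambda_W\to H^1(T_j;\Z)$ is given by an integer $2\times2$ matrix with nonzero determinant $D_j$. Multiplying by the adjugate matrix shows that $c_j(\alpha)$ divides $D_j\alpha$, hence divides $D_j$. So $c_j(\alpha)$ is the greatest common divisor of $D_j$ and the coordinates of $r_j(\alpha)$. Take $D=\prod_j|D_j|$.
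\end{proof}

\begin{lemma}\label{lem:realize}
Every family satisfies $L_0\le v(W)$. If $W$ is flexible, there is an integer $s\ge1$ such that $L_{ms}\le v(W)$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Let $\alpha^*$ be optimal. Choose a constant $B$ and an open conical neighborhood $U\subset W\cap C$ of $\alpha^*$ on which $|r_j(\alpha)|\le B\alpha(d_j)$ for all $j$. If $\alpha\in U$ is primitive and $p_j(\alpha)\le2$, then $j$ is free and $|w_j(\alpha)|\le2B$. Such classes lie in finitely many hyperplanes of $W$. Let $U'$ be the complement in $U$ of these hyperplanes.

Suppose $\alpha_k\in\Lambda_W$ are primitive, $|\alpha_k|\to\infty$, and their rays converge to the ray of some $\beta\in U'$. For large $k$ all prong numbers of $\alpha_k$ are at least $3$, so \eqref{eq:genus} gives $2g(\alpha_k)-2\ge x(\alpha_k)/3\to\infty$. By \eqref{eq:genusW},
\begin{equation}\label{eq:upper}
\limsup_k\,(2g(\alpha_k)-2)\,h(\alpha_k)\le y(\beta)h(\beta).
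\end{equation}
Such a sequence exists for every $\beta\in U'$ because $\dim W\ge2$. Marking no cusps and letting $\beta\to\alpha^*$, we obtain $L_0\le v(W)$.

Now let $W$ be flexible, with cusp $1$ free. By the Smith normal form we may write $\Lambda_W=\Z e_1\oplus\Z e_2\oplus\Lambda'$, where $r_1(\Lambda')=0$ and, in a suitable basis of $H^1(T_1;\Z)$,
\[
r_1(e_1)=(s,0),\qquad r_1(e_2)=(0,sb)
\]
for positive integers $s$ and $b$. Since $\dim W\ge3$, there is a primitive vector $\kappa_0\in\Lambda'$. Fix $m\ge1$ and consider the classes
\[
\alpha=m(t_1e_1+t_2e_2)+\kappa,\qquad \gcd(t_1,bt_2)=1,\quad \kappa\in\kappa_0+m\Lambda'.
\]
A prime dividing $\alpha$ would divide both $m$ and $\kappa$, hence $\kappa_0$. So $\alpha$ is primitive, and $r_1(\alpha)$ is $ms$ times a primitive vector.

Let $\beta\in U'$ have nonzero $e_1$-coordinate. For each prime $q>b$, choose $\tau>0$ so that the $e_1$-coordinate of $\tau\beta$ is $\pm mq$, and let $t_1=\pm q$ accordingly. We can choose $t_2$ not divisible by $q$, and $\kappa\in\kappa_0+m\Lambda'$, so that $|\alpha-\tau\beta|$ is bounded independently of $q$. As $q\to\infty$ this gives a sequence to which \eqref{eq:upper} applies, with $c_1(\alpha_k)=ms$. Marking cusp $1$ and letting $\beta\to\alpha^*$, we obtain $L_{ms}\le v(W)$.
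\end{proof}

\subsection{Limits of slopes}

\begin{lemma}\label{lem:slopes}
Fix a fully punctured cone $(X,C)$ and a set $J$ of cusps. Let $\alpha_k\in C$ be a sequence with $x(\alpha_k)h(\alpha_k)$ bounded. Suppose that for $j\in J$ we have $r_j(\alpha_k)=t_{j,k}w_{j,k}$, with $t_{j,k}>0$ and $w_{j,k}$ primitive and integral. After passing to a subsequence, there is a partition $J=J_0\sqcup J_\infty$ such that:
\begin{enumerate}
\item for $j\in J_0$, the vector $w_{j,k}=w_j$ is independent of $k$, and $t_{j,k}/x(\alpha_k)$ has a positive limit;
\item for $j\in J_\infty$, we have $t_{j,k}/x(\alpha_k)\to0$;
\item the subspace $W_0=\{\alpha\mid r_j(\alpha)\in\R w_j\text{ for all }j\in J_0\}$ contains every $\alpha_k$, and the cusps in $J_\infty$ are free for $W_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Observation \ref{obs:finite} we may assume $\alpha_k/x(\alpha_k)$ converges to some $\alpha_\infty\in C$. We may also assume that for each $j\in J$ the vectors $w_{j,k}$ are either all equal or pairwise distinct. This defines $J_0$ and $J_\infty$, and $|w_{j,k}|\to\infty$ for $j\in J_\infty$. Since $t_{j,k}=|r_j(\alpha_k)|/|w_{j,k}|$ and $r_j(\alpha_\infty)\ne0$, the first two claims follow. Clearly $\alpha_k\in W_0$. For $j\in J_\infty$ the subspace $r_j(W_0)$ contains infinitely many primitive vectors, so it is not a line.
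\end{proof}

We apply this lemma first to maps and then to families.

\begin{proposition}\label{prop:maps}
Let $f_k$ be a pseudo-Anosov map of $S_{g_k,n_k}$ with entropy $h_k$. Suppose $g_k\to\infty$, $n_k/g_k\to0$, and $(2g_k-2)h_k$ is bounded. After passing to a subsequence, there is a family $W$ such that:
\begin{enumerate}
\item each $f_k$ arises from a primitive class $\alpha_k\in W\cap C$ by marking a set of free cusps;
\item $v(W)\le\liminf_k\,(2g_k-2)h_k$;
\item if $n_k\to\infty$ then $W$ is flexible.
\end{enumerate}
\end{proposition}

\begin{proof}
By Observation \ref{obs:mark}, $f_k$ arises from a class $\alpha_k$ with $2g_k-2\le x(\alpha_k)\le4(2g_k-2)$ for large $k$. Thus $x(\alpha_k)h(\alpha_k)$ is bounded. By Observation \ref{obs:finite} we may assume that all $\alpha_k$ lie in one cone $(X,C)$ and have the same marked cusps. Apply Lemma \ref{lem:slopes} with $J$ the set of all cusps and $t_{j,k}=c_j(\alpha_k)$, and let $W=W_0$. Its pinned cusps are exactly those in $J_0$.

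For $j\in J_0$ the number $c_j(\alpha_k)$ is comparable to $g_k$, so it eventually exceeds $n_k$. Hence $j$ is unmarked, and $w_j(d_j)=p_j(\alpha_k)\ge3$. Since $W$ contains infinitely many primitive classes, $\dim W\ge2$. So $W$ is a family and the first claim holds.

By \eqref{eq:genusW} and Lemma \ref{lem:slopes}, $y(\alpha_k)=(1+o(1))(2g_k-2)$. This gives the second claim. If $W$ is rigid then $n_k$ is bounded, by Lemma \ref{lem:rigid}, which gives the third.
\end{proof}

\begin{proposition}\label{prop:families}
Let $W_k$ be a sequence of distinct families in one cone $(X,C)$, with bounded values. After passing to a subsequence, there is a flexible family $W_0$ with $v(W_0)\le\liminf_k v(W_k)$.
\end{proposition}

\begin{proof}
We may assume all $W_k$ have the same set $J$ of pinned cusps. Let $\alpha_k$ be optimal for $W_k$. By \eqref{eq:compare}, $x(\alpha_k)h(\alpha_k)$ is bounded, so Lemma \ref{lem:slopes} applies. A family is determined by the vectors $w_j$ at its pinned cusps. Hence $J_\infty\ne\varnothing$ and $W_k\subset W_0$.

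The cusps in $J_\infty$ are free for $W_0$ by the lemma, and the cusps outside $J$ are free for $W_0$ because they are free for $W_k$. So $W_0$ is a family with pinned set $J_0$. A cusp in $J_\infty$ is free for $W_0$ and pinned for $W_k$, so $\dim W_0>\dim W_k\ge2$. Thus $W_0$ is flexible. Finally,
\[
y_{W_0}(\alpha_k)=y_{W_k}(\alpha_k)+\sum_{j\in J_\infty}t_{j,k}=y_{W_k}(\alpha_k)+o(x(\alpha_k)).
\]
Multiplying by $h(\alpha_k)$ gives $v(W_0)\le v(W_k)+o(1)$.
\end{proof}

\section{Dependence on the number of punctures}

\subsection{Pinning a free cusp}

The following proposition is the main step in the paper.

\begin{proposition}\label{prop:improve}
Every flexible family $W$ contains a family of strictly smaller value. In particular $v(W)>L_0$.
\end{proposition}

\begin{proof}
Suppose cusp $1$ is free. Let $\alpha^*$ be optimal and put $u=r_1(\alpha^*)$.

First we choose slopes. There are distinct primitive vectors $z_k\in H^1(T_1;\Z)$ lying within a bounded distance of the ray $\R_{>0}u$. If the ray is irrational, use continued fraction convergents. If it contains a primitive vector $z$, extend $z$ to a basis $z,z'$ and take $z_k=kz+z'$. Put $s_k=|u|/|z_k|$. Then $s_k\to0$ and $|s_kz_k-u|=O(s_k)$.

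Let $\sigma\colon H^1(T_1)\to W$ be a linear right inverse of $r_1|_W$, and define
\[
\alpha_k=\alpha^*+\sigma(s_kz_k-u),\qquad W_k=\{\alpha\in W\mid r_1(\alpha)\in\R z_k\}.
\]
Then $r_1(\alpha_k)=s_kz_k$ and $|\alpha_k-\alpha^*|=O(s_k)$. Discarding finitely many terms, we may assume that $\alpha_k\in W_k\cap C$ and that no two of the $z_k$ are proportional.

Next we claim that $W_k$ is a family for large $k$. It is a rational hyperplane in $W$, so $\dim W_k\ge2$. It is cut out by conditions at pinned cusps. It remains to check the prong condition at each cusp $j$ which is free for $W$ but pinned for $W_k$. Such a cusp is pinned for $W_k$ exactly when $\ker(r_j|_W)\subset W_k$. If this happens for at most one $k$, we discard that term. If it happens for two indices $k\ne k'$, then
\[
\ker(r_j|_W)\subset W_k\cap W_{k'}=\ker(r_1|_W).
\]
Both kernels have codimension two, so $r_j|_W=A\circ r_1|_W$ for an invertible linear map $A$. The lines $r_j(W_k)=\R Az_k$ are then pairwise distinct, and their primitive generators $w_{j,k}$ satisfy $|w_{j,k}|\to\infty$. Therefore
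\[
w_{j,k}(d_j)=|w_{j,k}|\,\frac{\alpha_k(d_j)}{|r_j(\alpha_k)|}\longrightarrow\infty,
\]
since the fraction converges to a positive number. This argument includes the case $j=1$, and the claim follows.

Finally we compare values. Cusp $1$ is pinned for $W_k$ and $\ell_1(\alpha_k)=s_k$, so $y_{W_k}(\alpha_k)\le y_W(\alpha_k)-s_k$. By Theorem \ref{thm:entropy}, the function $y_Wh$ is analytic on the open subset $W\cap C$ of $W$. It has a minimum at $\alpha^*$, so $y_W(\alpha_k)h(\alpha_k)=v(W)+O(s_k^2)$. Hence
\[
v(W_k)\le v(W)+O(s_k^2)-s_kh(\alpha_k).
\]
As $h(\alpha_k)\to h(\alpha^*)>0$, the right side is less than $v(W)$ for large $k$. Lemma \ref{lem:realize} now gives $v(W)>v(W_k)\ge L_0$.
\end{proof}

\subsection{The threshold}

Let $L^*$ be the infimum of the values of all flexible families, with the convention that $\inf\varnothing=\infty$.

\begin{proposition}\label{prop:threshold}
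We have $L^*>L_0$. For each $K<L^*$ there are, up to homeomorphism, only finitely many families of value at most $K$, and they are all rigid.
\end{proposition}

\begin{proof}
By \eqref{eq:compare} and Observation \ref{obs:finite}, the families of value at most any given number lie in finitely many cones. If infinitely many had value at most $K<L^*$, Proposition \ref{prop:families} would produce a flexible family of value at most $K$. This is impossible, and the second statement follows.

For the first, recall that $L_0$ is finite, so we may assume $L^*$ is finite. Take flexible families in one cone whose values tend to $L^*$. Either one of them occurs infinitely often, or Proposition \ref{prop:families} applies to a subsequence. In both cases some flexible family has value exactly $L^*$. Proposition \ref{prop:improve} then gives $L^*>L_0$.
\end{proof}

\begin{theorem}[Punctures]\label{thm:punctures}
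We have $L_\infty>L_0$. Moreover, for every $K<L_\infty$ there are $n_0$ and $\eta>0$ such that $E(g,n)>K$ whenever $n_0\le n\le\eta g$.
\end{theorem}

\begin{proof}
Let $K<L^*$, and suppose no such $n_0$ and $\eta$ exist. Then for each $k$ there is a pair $(g_k,n_k)$ with $k\le n_k\le g_k/k$ and $E(g_k,n_k)\le K$. Apply Proposition \ref{prop:maps} to maps realizing $\delta_{g_k,n_k}$. We obtain a flexible family of value at most $K$, which contradicts the definition of $L^*$.

So the second statement holds with $L^*$ in place of $L_\infty$, and in particular $L_\infty\ge L^*$. Conversely, Lemma \ref{lem:realize} shows that $L_\infty\le v(W)$ for every flexible $W$. Hence $L_\infty=L^*$, and Proposition \ref{prop:threshold} finishes the proof.
\end{proof}

\section{Periodicity in the genus}

\subsection{The genera in a rigid family}

Fix $n\ge0$ and $K<L_\infty=L^*$. Let $\mathcal W$ be a finite list representing all families of value at most $K$. For $W\in\mathcal W$, let $D_W$ be given by Lemma \ref{lem:rigid} and define $a_W\ge1$ by $y_W(\Lambda_W)=a_W\Z$. Let $N$ be a common multiple of the numbers $a_WD_W$.

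For primitive integral $\alpha\in W\cap C$, put $\nu(\alpha)=\sum_{j\text{ free}}c_j(\alpha)$. We say a pair $(W,\nu)$ \textbf{occurs} in a residue class $\rho$ modulo $N$ if there are a primitive integral class $\alpha_0\in W\cap C$ and a set $I$ of free cusps with
\[
g(\alpha_0)\in\rho,\qquad \nu(\alpha_0)=\nu,\qquad \sum_{j\in I}c_j(\alpha_0)=n.
\]
By Lemma \ref{lem:rigid}, only finitely many pairs occur.

\begin{lemma}\label{lem:occur}
If $(W,\nu)$ occurs in $\rho$, then for $g\in\rho$ we have
\[
\frac1{\log\delta_{g,n}}\ge\frac{2g-2+\nu}{v(W)}-O(g^{-1/2}).
\]
\end{lemma}

\begin{proof}
Write $a=a_W$ and $D=D_W$, and let $\alpha_0$ and $I$ be as above. By \eqref{eq:genusW},
\[
2g-2+\nu=y(\alpha_0)+2(g-g(\alpha_0))\equiv y(\alpha_0)\pmod{aD}.
\]
So $q=(2g-2+\nu)/a$ is an integer congruent to $y(\alpha_0)/a$ modulo $D$. Let $\alpha^*$ be an optimal class, scaled so that $y(\alpha^*)=a$. Lemma \ref{lem:lattice}, applied to the function $y/a$, gives a primitive $\alpha\in\alpha_0+D\Lambda_W$ with
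\[
y(\alpha)=2g-2+\nu,\qquad |\alpha-q\alpha^*|=O(q^{1/4}).
\]
For large $g$ this class lies in $C$. By Lemma \ref{lem:rigid}, $c_j(\alpha)=c_j(\alpha_0)$ for every free $j$. Hence $g(\alpha)=g$, and $p_j(\alpha)=\alpha(d_j)/c_j(\alpha_0)\to\infty$ for every free $j$. Marking the cusps in $I$ shows that $\log\delta_{g,n}\le h(\alpha)$.

The analytic function $yh$ is constant on rays and has a minimum at $\alpha^*$, and $|\alpha/q-\alpha^*|=O(q^{-3/4})$. Therefore $y(\alpha)h(\alpha)=v(W)+O(q^{-3/2})$, and
\[
\frac1{h(\alpha)}=\frac{2g-2+\nu}{v(W)+O(g^{-3/2})}=\frac{2g-2+\nu}{v(W)}-O(g^{-1/2}).\qedhere
\]
\end{proof}

\subsection{Asymptotics along residue classes}

\begin{theorem}[Periodicity]\label{thm:periodic}
Let $n\ge0$ and $K<L_\infty$. There is an integer $N\ge1$ such that each residue class $\rho$ modulo $N$ satisfies one of the following.
\begin{enumerate}[label=(\alph*)]
\item $E(g,n)>K$ for all large $g\in\rho$.
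\item There are a real number $0<v_\rho\le K$ and an integer $\nu_\rho\ge n$ such that, for $g\in\rho$,
\[
\frac1{\log\delta_{g,n}}=\frac{2g-2+\nu_\rho}{v_\rho}+O(g^{-1/2}).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Take $N$ as above, and suppose (a) fails for $\rho$. Apply Proposition \ref{prop:maps} to maps realizing $\delta_{g,n}$, for the infinitely many $g\in\rho$ with $E(g,n)\le K$. This shows that some pair occurs in $\rho$.

Let $v_\rho$ be the least value of a family appearing in such a pair. Let $\nu_\rho$ be the largest $\nu$ such that $(W,\nu)$ occurs in $\rho$ with $v(W)=v_\rho$. Lemma \ref{lem:occur} gives one of the two inequalities in (b). In particular $\limsup_{g\in\rho}E(g,n)\le v_\rho$.

We claim that for all large $g\in\rho$,
\begin{equation}\label{eq:other}
\frac1{\log\delta_{g,n}}\le\frac{2g-2+\nu_\rho}{v_\rho}.
\end{equation}
Suppose this fails for infinitely many $g$. By Proposition \ref{prop:maps}, infinitely many of the corresponding minimizers arise from classes $\alpha$ in one family $W$ with $v(W)\le v_\rho$, by marking free cusps. We may take $W\in\mathcal W$, and then $(W,\nu(\alpha))$ occurs in $\rho$. It follows that $v(W)=v_\rho$ and $\nu(\alpha)\le\nu_\rho$. Hence
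\[
\frac1{\log\delta_{g,n}}=\frac{y(\alpha)}{y(\alpha)h(\alpha)}\le\frac{2g-2+\nu(\alpha)}{v(W)}\le\frac{2g-2+\nu_\rho}{v_\rho}.
\]
This is a contradiction, so \eqref{eq:other} holds and (b) follows.
\end{proof}

\begin{corollary}\label{cor:limit}
The sequence $E(g,0)$ converges to $L_0$ along an arithmetic progression. The following are equivalent:
\begin{enumerate}
\item $g\log\delta_g$ converges;
\item $g\log\delta_g$ converges along a set of density one;
\item $\limsup_g\,(\log\delta_{g+1})/(\log\delta_g)\le1$.
\end{enumerate}
In particular, if $\delta_g$ is eventually nonincreasing then McMullen's limit exists.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:punctures} we can choose $K$ with $L_0<K<L_\infty$. Apply Theorem \ref{thm:periodic} with $n=0$. Call a residue class \emph{good} if $E(g,0)\to L_0$ along it. A class containing a subsequence along which $E(g,0)\to L_0$ cannot satisfy (a), so it satisfies (b) and is good. Hence at least one class is good, and (1) holds exactly when all classes are good.

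Since $L_0>0$, statement (1) implies (2) and (3). A set of density one meets every class in an infinite set. So under (2) the limit of $E(g,0)$ along that set is $L_0$, and every class is good. Under (3), if $\rho$ is good then so is $\rho+1$, and again every class is good.
\end{proof}

\begin{remark}
Given a family $W$, fill each pinned cusp of $X$ along the slope on which $w_j$ vanishes. The result is a fibered manifold $M$ with $H^1(M)=W$. The image of $H^1(M)$ in $H^1(\partial M)$ has dimension equal to the number of boundary tori. So if $W$ is rigid, then either $M$ is closed, or $M$ has two cusps and first Betti number two. By the proof of Theorem \ref{thm:periodic}, McMullen's limit exists exactly when the genera of the fibers in the finitely many families of value $L_0$ meet every residue class modulo $N$. We do not know whether they do.
\end{remark}

\begin{appendices}

\section{Primitive points near a ray}\label{app}

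We prove the lattice lemma used above. The argument is the sieve of Legendre.

\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a lattice of rank at least two and let $y\colon\Lambda\to\Z$ be a surjective homomorphism. Fix an integer $D\ge1$, a primitive $\alpha_0\in\Lambda$, and $\alpha^*\in\Lambda\otimes\R$ with $y(\alpha^*)=1$. For every positive integer $q\equiv y(\alpha_0)\pmod D$ there is a primitive $\alpha\in\alpha_0+D\Lambda$ with
\[
y(\alpha)=q,\qquad |\alpha-q\alpha^*|=O(q^{1/4}).
\]
\end{lemma}

\begin{proof}
Choose coordinates $\Lambda\cong\Z^r$ in which $y$ is the first coordinate, and write $\alpha_0=(b_1,\dots,b_r)$. We look for
\[
\alpha=(q,\ b_2+Dt_2,\ \dots,\ b_r+Dt_r).
\]
For $i\ge3$, choose $t_i$ so that the $i$th coordinate of $\alpha$ is within $D$ of that of $q\alpha^*$. No prime dividing $D$ can divide $\alpha$, since $\alpha_0$ is primitive. So $\alpha$ is primitive provided that $b_2+Dt_2$ is not divisible by any of the primes which divide $q$ but not $D$. Let $\omega$ be the number of these primes. Each of them excludes one residue class for $t_2$.

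By inclusion--exclusion, any $H$ consecutive integers contain at least
\[
H\prod_p\Big(1-\frac1p\Big)-2^\omega\ \ge\ 2^{-\omega}H-2^\omega
\]
allowed values of $t_2$, where the product runs over these primes. This is positive when $H>4^\omega$. Every prime $p>256$ satisfies $4\le p^{1/4}$, so $4^\omega\le4^{256}q^{1/4}$. We can therefore choose $t_2$ so that the second coordinate of $\alpha$ is within $O(q^{1/4})$ of that of $q\alpha^*$.
\end{proof}

\end{appendices}

\begin{thebibliography}{DLLP26}

\bibitem[AD10]{AD10} J.~W. Aaber and N.~M. Dunfield. Closed surface bundles of least volume. \emph{Algebr. Geom. Topol.} 10 (2010), 2315--2342.

\bibitem[Ago11]{Ago11} I.~Agol. Ideal triangulations of pseudo-Anosov mapping tori. In \emph{Topology and geometry in dimension three}, Contemp. Math. 560 (2011), 1--17.

\bibitem[DLLP26]{DLLP26} P.~Dehornoy, E.~Lanneau, L.~Liechti and Q.~Perroud. The orientation-reversing minimal stretch factor problem in small genus. arXiv:2610.19828.

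\bibitem[Far06]{Far06} B.~Farb. Some problems on mapping class groups and moduli space. In \emph{Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74 (2006), 11--55.

\bibitem[FLM11]{FLM11} B.~Farb, C.~J. Leininger and D.~Margalit. Small dilatation pseudo-Anosov homeomorphisms and 3-manifolds. \emph{Adv. Math.} 228 (2011), 1466--1502.

\bibitem[Fri79]{Fri79} D.~Fried. Fibrations over $S^1$ with pseudo-Anosov monodromy. In \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979), Expos\'e 14.

\bibitem[Fri82]{Fri82} D.~Fried. Flow equivalence, hyperbolic systems and a new zeta function for flows. \emph{Comment. Math. Helv.} 57 (1982), 237--259.

\bibitem[Hir10]{Hir10} E.~Hironaka. Small dilatation mapping classes coming from the simplest hyperbolic braid. \emph{Algebr. Geom. Topol.} 10 (2010), 2041--2060.

\bibitem[HT22]{HT22} E.~Hironaka and C.~C. Tsang. Standardly embedded train tracks and pseudo-Anosov maps with minimum expansion factor. Preprint, 2022.

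\bibitem[KKT13]{KKT13} E.~Kin, S.~Kojima and M.~Takasawa. Minimal dilatations of pseudo-Anosovs generated by the magic 3-manifold and their asymptotic behavior. \emph{Algebr. Geom. Topol.} 13 (2013), 3537--3602.

\bibitem[KT13]{KT13} E.~Kin and M.~Takasawa. Pseudo-Anosovs on closed surfaces having small entropy and the Whitehead sister link exterior. \emph{J. Math. Soc. Japan} 65 (2013), 411--446.

\bibitem[Lan19]{Lan19} M.~Landry. Stable loops and almost transverse surfaces. arXiv:1903.08709.

\bibitem[McM00]{McM00} C.~T. McMullen. Polynomial invariants for fibered 3-manifolds and Teichm\"uller geodesics for foliations. \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 33 (2000), 519--560.

\bibitem[Pen91]{Pen91} R.~C. Penner. Bounds on least dilatations. \emph{Proc. Amer. Math. Soc.} 113 (1991), 443--450.

\bibitem[Thu86]{Thu86} W.~P. Thurston. A norm for the homology of 3-manifolds. \emph{Mem. Amer. Math. Soc.} 59 (1986), no.~339, 99--130.

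\bibitem[TZ24]{TZ24} C.~C. Tsang and X.~Zeng. Minimum dilatations of pseudo-Anosov braids. Preprint, 2024.

\bibitem[Yaz20]{Yaz20} M.~Yazdi. Pseudo-Anosov maps with small stretch factors on punctured surfaces. \emph{Algebr. Geom. Topol.} 20 (2020), 2095--2128.

\end{thebibliography}

\end{document}
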